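# The order of the price of anarchy in fluid queueing networks

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines, up to a factor $\log\log n$, how inefficient a dynamic equilibrium can be in the fluid queueing model with one origin-destination and a constant inflow rate. On a network with $n$ nodes, an equilibrium takes at most $O(\log^2 n)$ times the optimal time to deliver a given mass. We construct acyclic networks on which it takes $\Omega(\log^2 n/\log\log n)$ times the optimal time. The same bounds hold for the average arrival time. In particular, the conjectured bound $e/(e-1)$ and the monotonicity conjecture of Correa, Cristi and Oosterwijk are false.

## 1. Introduction

In the fluid queueing model of Vickrey [11], selfish particles cross a network whose edges have a travel time and a queue with a fixed service rate. Koch and Skutella [8] described the derivatives of its equilibria. Cominetti, Correa and Larré [3] proved that equilibria exist and can be built by integrating these derivatives. The basic economic question about the model is how much time is lost through lack of coordination. The loss is measured by the *price of anarchy*: the worst ratio between the time an equilibrium takes to deliver a given mass and the least time in which that mass can be delivered.

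Bhaskar, Fleischer and Anshelevich [1] showed that the ratio is at most $e/(e-1)$ if a planner may first reduce capacities. Correa, Cristi and Oosterwijk [5] showed that reducing the inflow rate is enough. They conjectured that a lower inflow rate never makes an equilibrium finish earlier, which would make $e/(e-1)$ the price of anarchy in general. This *monotonicity conjecture* holds on some series-parallel networks [5, 2], and the general question is listed as open in [9, 2]. We return to the literature in §8.

*Our Contribution.* Let $\mathrm{PoA}(n)$ be the price of anarchy over networks with at most $n$ nodes.

**Theorem 1.** *There is a constant $c>0$ such that, for all large $n$,*
$$c\,\frac{\ln^2 n}{\ln\ln n}\ \le\ \mathrm{PoA}(n)\ \le\ 288\ln^2(21n).$$
*The lower bound is attained on acyclic networks. Both bounds also hold for the average arrival time.*

The square has a simple origin. A unit of flow can create about one unit of queue each time it is spread out by a constant factor. Queues created at very short time scales are harmless in themselves. However, a draining queue concentrates flow again, and in this way queues can be traded for queues at a longer time scale. We show that a trade across a factor $n$ in scale can be made with relative loss $O(\log\log n/\log n)$. So the gains from $\log n/\log\log n$ ranges of scales can be accumulated, and each range contributes $\log n$. The upper bound shows that little more is possible.

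*Organization of the paper.* Section 2 recalls the model and §3 proves the upper bound. In §4 we introduce plans, which let us prescribe an equilibrium and derive the network from it. Section 5 describes the building blocks, §6 carries queues across time scales, and §7 proves the lower bound. In §8 we compare with earlier work and list open questions. Appendix §9 proves that plans can be realized.

## 2. The model

A network is a directed graph with $n$ nodes, a source $s$, a sink $t$, service rates $\nu_e>0$ and travel times $\tau_e\ge0$. Every node is reachable from $s$, and every cycle has positive travel time. A mass $M$ enters at $s$ at a constant rate $u$, starting at time $0$. Flow entering an edge $e$ joins a first-in-first-out queue served at rate $\nu_e$, and then travels for $\tau_e$ time units.

### 2.1. Dynamic equilibrium

Index the particles by $\varphi\in[0,M]$. Let $\ell_v(\varphi)$ be the earliest time at which particle $\varphi$ can reach $v$, so that $\ell_s(\varphi)=\varphi/u$. For $e=vw$, let $x_e(\varphi)$ be the mass that enters $e$ by time $\ell_v(\varphi)$. A flow over time is a *dynamic equilibrium* if almost every particle follows a quickest path. An equilibrium exists [3, Theorem 5].

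We use the following properties of equilibria [3, Proposition 2 and Theorems 1, 2]. The functions $\ell_v$ and $x_e$ are nondecreasing and absolutely continuous, with $x_e(0)=0$. The queueing delay that particle $\varphi$ finds on $e=vw$ is $q_e=[\ell_w-\ell_v-\tau_e]_+$, and $q_e(0)=0$. For almost all $\varphi$:

- **(E1)** $x'$ is an acyclic $s$-$t$ flow of value $1$;
- **(E2)** $x_e'>0$ implies $\ell_w-\ell_v\ge\tau_e$;
- **(E3)** $x'_e\le\nu_e\ell_w'$, with equality if $q_e>0$.

### 2.2. Price of anarchy

The makespan of the equilibrium is $T=\ell_t(M)$. Let $T^*$ be the least makespan of any flow over time that respects the service rates, the travel times and the inflow, with waiting allowed. Then $\mathrm{PoA}(n)$ is the supremum of $T/T^*$.

Two standard facts relate $T^*$ to static flows $y\le\nu$.

- If $y$ has value $|y|\le u$ and uses paths of length at most $\tau$, then $T^*\le M/|y|+\tau$ [7].
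- Dividing the total edge flows of an optimum by $T^*$ gives a static flow with $|y|=M/T^*$ and $\sum_e\tau_ey_e\le|y|T^*$ [6].

## 3. The upper bound

Put $p=12n$, $a=\ln(3p^2)$ and $\varepsilon=1/(12a^2)$.

**Proposition 2.** *For $e=vw$ let $Q_e=[\min\{\ell_w(M),T\}-\min\{\ell_v(M),T\}-\tau_e]_+$. Then*
$$\sum_e\nu_eQ_e\,(Q_e/T)^\varepsilon\le 4M/\varepsilon .$$

*Proof.* Choose units so that $M=T=1$. By (E1) and (E3), $\ell_t$ is strictly increasing. By (E2), the nodes that carry flow at $\varphi<1$ therefore have labels below $1$. So we may replace each $\ell_v$ by $\min\{\ell_v,1\}$ and redefine $q_e$ accordingly. Conditions (E1)–(E3) persist, with $q_e(0)=0$ and $q_e(1)=Q_e$.

Let $\lambda_v=\ell_v'$ and $f_v(\varphi)=\ell_v(1)-\ell_v(\varphi)$. For almost all $\varphi$, both are positive at every node that carries flow. Put $H_v=H(\lambda_v,f_v)$, where
$$H(\lambda,f)=f^\varepsilon\Big(\ln\frac{\lambda}{pf}+\frac1\varepsilon\Big),\qquad \partial_fH=\varepsilon f^{\varepsilon-1}\ln\frac\lambda{pf}.$$
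Since $f_s\le\lambda_s$, we have $H_s\ge0$. Flow conservation then gives
$$\sum_{e=vw}x_e'(H_w-H_v)=H_t-H_s\le \frac1\varepsilon+\frac{f_t^{\varepsilon-1}\lambda_t}{p}.\tag{1}$$

*One edge.* Let $e=vw$ carry flow and put $z=\lambda_v/\lambda_w$. We claim that
$$H_w-H_v\ \ge\ f_w^\varepsilon(1-z)-6f_w^{\varepsilon-1}\lambda_w/p-\varepsilon f_w^\varepsilon D_e .\tag{2}$$
Here $D_e=0$ if $f_v\ge f_w$. Otherwise $D_e=J\min\{J,\ln(f_w/f_v)\}$, with $J=\ln_+(3pf_w/\lambda_w)$.

Suppose first that $f_v\ge f_w$, and let $y=\lambda_w/(pf_w)$. The function $H(\lambda_v,\cdot)$ increases up to $\lambda_v/p$ and then decreases. If $zy\le1$, then $H_v\le H(\lambda_v,f_w)=H_w+f_w^\varepsilon\ln z$, which gives (2). If $zy>1$, then $H_v\le f_w^\varepsilon(zy)^\varepsilon/\varepsilon$ and $-\ln y<\ln z$. So it suffices to check
$$((zy)^\varepsilon-1)/\varepsilon+\ln z\le z-1+6y .$$
For $z<6$, bound the first term by $zy$. For $z\ge6$, bound it by $2\sqrt{zy}\le z/2+2y$ and use $\ln z\le z/2-1$.

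Suppose now that $f_v<f_w$, and let $\tilde\lambda=\max\{\lambda_v,\lambda_w/3\}$. Then $H_v\le H(\tilde\lambda,f_v)$ and $H_w-H(\tilde\lambda,f_w)\ge f_w^\varepsilon(1-z)$. On $[f_v,f_w]$, the derivative $\partial_fH(\tilde\lambda,f)$ is negative only for $f>\tilde\lambda/p$, and there it is at least $-\varepsilon f_w^\varepsilon J/f$. Integrating proves (2).

*The gain.* Write $\nu,q,Q$ for $\nu_e,q_e,Q_e$. Almost everywhere
$$x_e'f_w^\varepsilon(1-z)\ge\nu f_w^\varepsilon q',$$
where the left side is read as $0$ if $x_e'=0$. For $q>0$ this follows from (E3). For $q=0$ both sides vanish, by (E2). Since $q\ge Q-f_w$ and $f_w(0)\ge Q$, integration by parts gives
$$\int_0^1f_w^\varepsilon q'\,d\varphi=\int q\,d(-f_w^\varepsilon)\ge\int_0^Q(Q-f)\,\varepsilon f^{\varepsilon-1}df=\frac{Q^{1+\varepsilon}}{1+\varepsilon}.$$

*The loss.* By (E2), $f_w-f_v\le Q$ whenever $e$ carries flow. So $D_e=0$ if $Q=0$. Otherwise let $j=f_w/Q$. Then $J\le\ln(3p\max\{j,1\})+\ln_+(Q/\lambda_w)$, and $\ln(f_w/f_v)\le2/j$ for $j>2$. We use $x_e'\le\nu\lambda_w$, together with $\lambda\ln_+^k(Q/\lambda)\le Q$ for $k=1,2$.

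- Where $j\le2$, we have $x_e'D_e\le\nu(2a^2\lambda_w+2Q)$. This integrates to at most $\nu Q(4a^2+2)$.
- Where $2<j\le p$, we have $x_e'D_e\le\nu Q(2a\lambda_w/f_w+1)$. This integrates to at most $\nu Q(a^2+1)$.
- Where $j>p$, we have $x_e'f_w^\varepsilon D_e\le2a\,x_e'/p+\nu Q^{1+\varepsilon}$.

In the first two cases $f_w^\varepsilon\le(pQ)^\varepsilon\le1.01\,Q^\varepsilon$. Hence
$$\int_0^1\varepsilon x_e'f_w^\varepsilon D_e\,d\varphi\le\tfrac12\nu Q^{1+\varepsilon}+2\varepsilon a\,x_e(1)/p .$$

Insert these bounds in (1) and integrate. We have $\sum_ex_e(1)\le n$ and $\int f_w^{\varepsilon-1}\lambda_w\le1/\varepsilon$, and at most one unit of flow enters each node. Therefore
$$\Big(\frac1{1+\varepsilon}-\frac12\Big)\sum_e\nu_eQ_e^{1+\varepsilon}\le\frac1\varepsilon\Big(1+\frac1p+\frac{6n}p\Big)+1\le\frac{1.6}{\varepsilon}.\qquad\square$$

*Proof of the upper bound in Theorem 1.* Along any simple $s$-$t$ path, $T\le M/u+\sum(\tau_e+Q_e)$. Also $M/u\le T^*$, and
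$$Q_e\le T/(4n)+(4n)^\varepsilon Q_e(Q_e/T)^\varepsilon.$$
Average over the paths of the static flow obtained from an optimum in §2.2. Proposition 2 gives $\frac34T\le2T^*+4.04\,T^*/\varepsilon$. Thus
$$T\le6T^*/\varepsilon\le288\ln^2(21n)\,T^*.$$
Applied to each initial mass $\varphi$, this bound also controls the average arrival time. $\square$

## 4. Plans

We design equilibria in a limiting model, in which the inflow rate and some capacities are infinite.

**Definition 3.** A *plan* is an acyclic graph containing $s$ and $t$, whose edges are *links* and *servers*. Each server has a capacity $\nu_e$. Each node has a label $L_v(\theta)$ and each edge has a cumulative flow $x_e(\theta)$, for $\theta\in[0,\Theta]$. These functions are nondecreasing and piecewise linear, with finitely many pieces. Flows are continuous and start at $0$, and $x'$ is an $s$-$t$ flow. Labels are right-continuous and may jump. We require $L_s=0$. The label $L_t$ is continuous, starts at $0$, and increases exactly when $x'\ne0$. Moreover:

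- **(S)** for each server $vw$, $\ L_w(\theta)=\max_{\psi\le\theta}\{L_v(\psi)+(x_e(\theta)-x_e(\psi))/\nu_e\}$;
- **(L)** whenever a link $vw$ carries flow, $L_w-L_v$ equals its maximum over $[0,\Theta]$.

Condition (S) says that the head of a server is never below its tail. While the head is ahead, it grows by $1/\nu_e$ per unit of flow. Otherwise it is pushed by the tail.

The parameter $\theta$ only orders events, so we may insert pauses. To *raise* a node is to let its label jump. We may add a constant to all labels in a set of nodes that no server enters or leaves. A node with no incoming edge is given an unused link from $s$.

Say that $w$ *dominates* $v$ at time $\theta$ if, from every earlier time up to $\theta$, the label of $w$ has grown at least as much as that of $v$. Domination is transitive. A link $vw$ used during a single interval satisfies (L) under three conditions:

1. $w$ dominates $v$ at the start of the interval;
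2. both grow equally during it;
3. the later growth of $w$ never exceeds that of $v$.

In most of our links $w$ is constant afterwards, so only domination needs checking.

**Proposition 4.** *Given a plan of total mass $M$, replace each server by an edge with the same capacity and travel time $0$, followed by a new node and a link of travel time $0$. Give each original link $vw$ the travel time*
$$\max(L_w-L_v)-(L_w-L_v)(0)\ge0 .$$
*For each inflow rate $u$, give the links capacities so large that they never have queues. Then, as $u\to\infty$, the equilibrium label $\ell_t$ converges uniformly to $L_t$, viewed as a function of the mass sent.*

The proof is in §9.

## 5. Building blocks

Fix a large integer $r$, and put $N=2^r$ and $P=r^2$. Constants in $O(\cdot)$ are absolute.

We first pretend that certain queues, called stores, can be created for free. A ladder then creates them with real flow, at about $\ln N$ units of queue per unit of flow, but it leaves the flow spread out by a factor $N$. A compressor concentrates the flow again by draining other stores, and those can be much shorter.

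### 5.1. Collectors

Consider disjoint time intervals $1,\dots,I$, called *steps*. In step $i$ a node $o_i$ emits flow while its label grows continuously. Let $m_i$ and $\alpha_i$ be the mass emitted and the growth since the start of the step. In an *idle* step there is no node $o_i$, the mass $m_i$ is $0$, and $\alpha_i$ is ours to choose.

A *collector* of capacity $C$ is a path $z_0,\dots,z_{I+1}$ of servers of capacity $C$, with links $o_iz_i$ and $sz_i$. Its *end* is $z_{I+1}$. Before the first step all its nodes share one arbitrary label function, and from then on they move only during steps. In step $i$:

- the nodes before $z_i$ are constant;
- $z_i$ grows by $\alpha_i$;
- the later nodes grow by $\alpha_i+m_i/C$.

The server $z_{i-1}z_i$ carries a flow $C\alpha_i$, drawn from $s$. This flow joins that of $o_i$ and continues to the end.

**Lemma 5.** *If the end dominates $o_i$ at the start of step $i$, for every $i$, then the collector satisfies (S) and (L). In its steps the end emits $C$ units of flow per unit of growth.*

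*Proof.* In the steps, each server carries $C$ units per unit of growth of its head, and the head is never below the tail. The node $z_i$ has the label of the end before step $i$ and is constant after it. The link $sz_{i-1}$ is used only once $z_{i-1}$ has its final label. $\square$

Suppose the steps have total mass $m$ and $\sum\alpha_i=E$. The *thrifty* capacity $C=m/(rE)$ makes the end grow by $(r+1)E$ and emit a mass $(1+1/r)m$.

### 5.2. Stores and ladders

A *store* with capacity $\nu$, $k$ cells of length $\delta$, and margin $\rho$ is a path $v_0,\dots,v_k$ of servers of capacity $\nu$. It is attached to the rest of the plan by links, and only $v_0$ has incoming links. Its *length* is $q=k\delta$ and its *volume* is $\nu q$.

A store is exempt from (S) during one interval, its *loading*, in which it carries no flow. Before the loading its nodes share a label $b(\theta)$, whose last value we call $b$. At the start of the loading $v_0$ jumps to $b+\rho$. At the end each $v_l$ jumps to $b+\rho+l\delta$. From then on (S) applies again, with the queues so created. We always send into a store at most $\nu$ units of flow per unit of growth of $v_0$.

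Subdividing a cell does not affect (S). For $0\le\zeta\le q$, let $\Lambda(\zeta,\theta)$ be the label of the point that the loading left at $b+\rho+\zeta$. No server of the store receives more than $\nu$ units per unit of growth of its tail, so no delay ever increases. Hence
$$\Lambda(\zeta,\theta)-\zeta\ \text{ is nonincreasing in }\zeta.\tag{3}$$

Let $g_0=1$ and $g_{j+1}=g_j+d_j$, where $d_j$ is the largest power of $2$ not exceeding $\max\{1,g_j/r\}$. Let $h$ be the first index with $g_h\ge N$, so that $g_h<2N$. For $g_j\ge r$ we have $d_j/g_{j+1}\ge\frac r{r+1}\ln(g_{j+1}/g_j)$. Therefore
$$\eta:=\sum_{j<h}\frac{d_j}{g_{j+1}}\ \ge\ \ln N-O(\ln r).$$
Once, in §7.4, we take $h=1$ instead, and then $\eta=1/2$.

**Lemma 6 (ladders).** *Consider stores with the same $k$, $\delta$, $b$ and loading interval, and with total capacity at most $\eta C$. Let $\delta$ be a multiple of $N\omega$, and let the margin be $\rho=4N\omega$. Let $z$, the* base, *be a node with these properties:*

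- *outside the loading, $L_z$ is at least every label of the stores;*
- *during the loading, $L_z$ grows continuously from $b$ by a multiple of $\omega$ that is at least $q+\rho$, and $z$ emits $C$ units of flow per unit of growth.*

*Let* window $i$ *be the period in which $L_z$ goes from $b+i\omega$ to $b+(i+1)\omega$. Let $\beta$ be a label function that, before the loading, stays at least $\rho$ below $L_z$ and below the labels of the stores.*

*Then the servers of the stores can be replaced by servers and links obeying (S) and (L). The labels of the $v_l$, and the flows into and out of the stores, are unchanged. The flow of window $i$ leaves from a new node $o_i$, a* top. *Its label is $\beta$ before the loading, and $L_z$ from the start of the loading until window $i$. It grows $g_h$ times as fast as $L_z$ in that window and is constant afterwards. There are $O(h)$ new nodes per store and window.*

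*Proof.* It suffices to treat one store of capacity $\eta C$. The ladders of several stores share the base and the tops. Spare capacity is given to a fictitious store that follows $z$ until the loading and is never used.

*The loading.* For each window $i$ and each $0\le j<h$, take a server $(i,j)$ of capacity $C/g_{j+1}$. In window $i$ the flow goes from $z$ through $(i,0),\dots,(i,h-1)$ to $o_i$, these being joined by links.

From the start of the loading until window $i$, both ends of $(i,j)$ have label $L_z$. In window $i$ its tail grows $g_j$ times, and its head $g_{j+1}$ times, as fast as $L_z$. Both then stay constant until the loading ends. The server is left with a queue from $b+(i+g_j)\omega$ to $b+(i+g_{j+1})\omega$, and the queue of $(i+d_j,j)$ starts where this one stops.

*Strands.* Assign to $(i,j)$ the integer $y$ with
$$2g_h-g_{j+1}<y\le2g_h-g_j,\qquad y\equiv i+g_j\pmod{d_j}.$$
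Then $g_h\omega<y\omega<\rho$, and $y$ decreases strictly as $j$ increases. Give the tail of $(i,j)$ the coordinate $\zeta=(i+g_j-y)\omega$ and its head the coordinate $\zeta+d_j\omega$. Call the server *early* if $\zeta<0$, *late* if $\zeta\ge q$, and *regular* otherwise.

Since $d_j\omega$ divides $\delta$, the regular servers with a given $y$, joined in order by links, form a subdivided copy of the store. Call it a *strand*. Link $v_0$ to its first node, and link its head of coordinate $l\delta$ to $v_l$. The capacities of the strands add up to $\sum_jd_jC/g_{j+1}=\eta C$. We split the flow of the store among them in proportion to capacity.

*Labels outside the loading.* Before the loading, both ends of a server have label $b(\theta)+y\omega-\rho$. After the loading:

- a node of coordinate $\zeta$ on a regular server has label $\Lambda(\zeta,\theta)+y\omega-\rho$;
- both ends of an early server have label $\Lambda(0,\theta)+y\omega-\rho$;
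- late servers stay constant.

Thus (S) holds everywhere.

*Links of the strands.* Outside the loading, the links from $v_0$, within a strand, and to $v_l$ have the constant label differences $y\omega-\rho$, $0$ and $\rho-y\omega$. During the loading the differences are no larger. Indeed, the first node of the strand stays at or below $b+y\omega$ while $v_0$ is at $b+\rho$. The tail of $(i+d_j,j)$ never passes the head of $(i,j)$. The nodes $v_l$ stay at $b$.

*Links of window $i$.* These have difference $0$ when used, and we show that the difference is never positive. During the loading this is clear. Before the loading it holds because $y$ decreases with $j$ and all the labels lie between $\beta$ and $L_z$.

After the loading, the growth of a node since its window is nonincreasing in its coordinate, by (3). The tail of $(i,j+1)$ has a larger coordinate than the head of $(i,j)$, so it grows no more. Finally, the tail of $(i,0)$ stays at or below $L_z$ by hypothesis, and $o_i$ is constant. $\square$

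### 5.3. Compressors and passes

Fix $A\ge2N\omega$. Follow each top $o_i$ by a server of capacity $C\omega/A$. Its head $\bar o_i$ has the label of $o_i$ until window $i$, and grows by $A$ in that window.

In §6 and §7 we lead this flow into a loaded store, so that it leaves in $A/\delta'$ consecutive sub-windows. In each sub-window it leaves from a different node, a *gate*, which grows by $\delta'$.

Let $\kappa=r/(r+1)$. To each gate we attach a *compressor*, a chain of $R$ one-cell stores joined by links. The $j$-th store has capacity $(C\omega/A)\kappa^{-j}$ and length $\delta'\kappa^j/r$. When the flow passes, its first node grows by $\delta'\kappa^{j-1}$ and its last node by $\delta'\kappa^j$, which exactly empties it. Afterwards both are constant, so (L) reduces to domination for these links.

The $j$-th stores of all the compressors form the $j$-th *layer*. Each layer has volume $1/r$ per unit of flow.

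Let $R$ be the least integer such that $\epsilon:=\kappa^RA/\omega\le1/P$. The layers then have total volume
$$R/r\le(1+1/r)\ln(PA/\omega)+1/r\tag{4}$$
per unit of flow.

Let the compressors feed a collector of capacity $C/(1-\epsilon)$. In a sub-window the base grows by $\omega\delta'/A$, and the end of this collector grows by $\epsilon\omega\delta'/A+(1-\epsilon)\omega\delta'/A$. So the end keeps pace with the base, and it can serve as the base of another ladder that runs at the same time.

We call the structure from one base to the next a *pass*. Up to $P$ passes can run in series. If the first has rate $C$, all have rates between $C$ and $3C$.

## 6. Carrying queues across time scales

### 6.1. Batches and supplies

In this section we allow the outgoing nodes of a store to be displaced. A *loose store* has margin $0$ and carries no flow before its loading. After the loading, the label of $v_l$, for $l\ge1$, is $G+\Lambda(l\delta,\theta)$, where $G$ is a shift to be chosen. The shift does not affect later growth, so compressors may be built from loose stores.

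A *batch* is a set of loose stores with the same $k$, $\delta$, $G$, loading interval and prior label $b(\theta)$, whose first nodes grow by at most $(r+1)q$ after the loading. Each layer of §5.3 satisfies this bound.

A loose store can be split into parallel *shares*, which divide its capacity and its flow in proportion. A share is an ordinary store of some margin $\rho$. It has label $b(\theta)$ before the loading of the batch. Within that interval it rises by some $y$ with $y+\rho\le G$, and it is then loaded. From then on its labels are $y+\rho+\Lambda$.

We link $v_0$ to the first node of the share, and the other nodes of the share to the corresponding $v_l$. These links satisfy (L): their label differences are $y+\rho$ and $G-y-\rho$ after the loading, and no larger before.

A *supply* of mass $m$ and growth $G$ for a batch is a system of servers and links, obeying (S) and (L), that loads all the shares by ladders. It draws a mass $m$ from $s$ during the loading and emits it from the end of a collector, its *exit*. The exit has label $b(\theta)$ before the loading, grows by $G$ during it, and is constant afterwards. In a topological order, our supplies can be placed after the first nodes of the batch and before its other nodes.

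**Lemma 7.** *Let $X$ be the end of a collector, and let $c$ be a label function that grows no more than $L_X$ on any interval. Load a list of supplied batches in turn, as follows. Each batch has label $c$ until its own loading, during which $c$ is constant and the exit of the supply feeds a step of $X$. After each loading, $X$ makes an idle step of length $G+q$, in which $c$ also grows by $G+q$.*

*Then $X$ dominates each exit. After the idle step, $c$ dominates all nodes of the batch for as long as they do not move.*

*Proof.* The exit and the batch follow $c$ until the loading. The nodes of the batch then jump by at most $G+q$, and $c$ grows by this amount afterwards. $\square$

We call this *loading the list along $c$*.

### 6.2. Efficient supplies

**Proposition 8.** *A batch of $J$ one-cell stores, with length $q$ and total volume $W$, has a supply of mass $O(W\ln r/r^2)$ and growth at most $2^{O(r)}q$, with $2^{O(r)}J$ nodes.*

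*Proof.* We treat batches with $k\in\{1,3N\}$ cells. Put $\omega=\delta/(4rN)$, $\rho=4N\omega$ and $q_0=q+\rho\le(1+1/r)q$. Scaling all capacities and flows scales mass and volume alike, and leaves the labels unchanged.

*Runs.* Let $z$ be the end of a collector of capacity $C$ that has label $b(\theta)$ before the loading. Suppose its steps make it grow by $(B+r+2)q_0$, with $B\ge r^2$. Cut this growth into blocks of length $q_0$.

In each of the first $B$ blocks, apply Lemma 6 with $\beta=L_z-\rho$ to one share of every store. These shares have total capacity $\eta C$ and follow $z$ until their block. In the remaining blocks apply the lemma with no stores. The labels of a share never exceed the start of its block by more than $\rho+(r+2)q$, so they stay at or below $L_z$, as the lemma requires.

This *run* loads a volume $B\eta Cq$. That is $(1-O(1/r))\eta$ times the mass emitted by $z$.

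*Extension.* Suppose a part of each store has a supply of growth at least $(r^2+r+2)q_0$. Lengthen this growth to a multiple of $q_0$ by an idle step. Use the exit as the base of a run that loads the remaining parts.

The tops feed a new thrifty collector, which has label $b(\theta)$ before the loading. At the start of each block it makes an idle step of length $\rho$, while the base pauses. Until its window, a top follows the base except for one jump by $\rho$, so the new collector dominates it.

If the given supply uses mass $\alpha$ per unit of volume, the extended supply uses at most
$$\frac{1+O(1/r)}{1/\alpha+r/2}.\tag{5}$$
Its growth is $O(rN)$ times larger.

Starting instead from a collector with one idle step and no shares gives a supply $\Sigma_0$. It has mass at most $2/r$ per unit of volume, and growth at most $r^{O(1)}Nq$.

*Transfer.* Given the supplies $\Sigma_d$, we construct $\Sigma_{d+1}$. Put $A=(r^2+r+2)q_0$. Take $P$ passes in series, each performing a run with $B=r^2$. Choose the first rate so that together they load the whole batch. The first base is driven by an idle step. The compressors of the last pass feed a thrifty collector, whose end $X$ is the exit.

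Each $\bar o_i$ is linked to its own *absorber*, a loose store of capacity $C\omega/A$ with $3N$ cells of length $\delta'=A/N$. When window $i$ starts, the first node of the absorber jumps by $2A$, and in the window it grows by $A$. It pushes the nodes $v_{2N},\dots,v_{3N-1}$ one after another, and these are the gates. The absorbers of one pass form a batch.

Before the passes run, we load under $X$ the following list: the absorbers of pass 1, the layers of pass 1 in order, the absorbers of pass 2, and so on. The list is loaded along a function $c$ that initially equals $b(\theta)$. Absorbers are supplied by $\Sigma_d$, and layers by the extension of $\Sigma_d$. The base and the shares of a pass follow $c$ until its absorbers are loaded.

We check domination.

- The first node of an absorber follows the base until the run and later jumps by $2A$. Meanwhile $\bar o_i$ gains at most $A+\rho$ before its window. So the absorber dominates $\bar o_i$.
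- By Lemma 7, each layer dominates the gates or the preceding layer.
- By the same lemma, the next base, or $X$, dominates the last layer.

All the remaining conditions were checked in §5.

*Accounting.* Let $\Phi$ be the total mass emitted by the $P$ bases. Then $W\ge(1-O(1/r))\eta\Phi$. The passes draw at most $3\Phi/P$ from $s$, and the absorbers have volume $3\Phi$. Since $PA/\omega\le r^{O(1)}Nk$, inequality (4) shows that the layers have volume at most $\Phi(\ln N+\ln k+O(\ln r))$.

Let $\alpha_d$ and $\alpha_d'$ be the mass per unit of volume of $\Sigma_d$ for $k=1$ and $k=3N$. By (5), there is $\vartheta=O(\ln r/r)$ such that
$$\alpha_{d+1}\le\frac{1+\vartheta}{1/\alpha_d+r/2}+O\Big(\frac{\alpha'_d}r+\frac1{r^3}\Big),\qquad
\alpha'_{d+1}\le\frac{3}{1/\alpha_d+r/2}+O\Big(\frac{\alpha'_d}r+\frac1{r^3}\Big).$$
We claim that
$$\alpha_d\le\frac6{r(d+1)},\qquad\alpha_d'\le\frac{18}{r(d+1)}$$
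for all $d\le d^*=\lfloor c_0r/\ln r\rfloor$, where $c_0$ is a small constant. This holds for $d=0$. Given it for $d$, the two right-hand sides above are at most $6$ and $18$ times $(1+O(\ln r/r))/(r(d+4))$. This is at most $1/(r(d+2))$ when $d\le d^*$, which proves the claim. So $\alpha_{d^*}=O(\ln r/r^2)$.

Suppose $\Sigma_d$ has growth at most $F_d$ times the length of its stores. The list has $r^{O(1)}$ batches. The absorbers have length $3A$. The layers have length at most $A/N$, which cancels the factor $N$ of the extension. Hence $F_{d+1}\le r^{O(1)}F_d$, and $F_{d^*}=2^{O(r)}$.

Finally, each run has $2^{O(r)}$ windows. Each batch in the list has $2^{O(r)}$ stores, a number that does not depend on $J$. The recursion has $r^{O(d^*)}=2^{O(r)}$ calls. This gives the bound on the number of nodes. $\square$

## 7. The lower bound

Let $K=\lfloor r^2/\ln r\rfloor$ and $\gamma=1/K$. We build short paths of total capacity $K$ and keep them blocked with stores, using only $O(1)$ units of flow per unit of time.

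Supplies displace the stores they load, so we use them only inside compressors. All other stores are loaded in place by ladders. These ladders need further stores, but of much smaller capacity, and we stop after ten levels.

### 7.1. Rounds and outlets

The plan has $r^4$ *rounds*. The sink $t$ is the end of a collector of capacity $C_0$, a large constant. In each round $L_t$ grows by $1+\gamma$, the last part by an idle step. Put $\chi=L_t/(1+\gamma)$.

For the levels $i=1,\dots,10$, set
$$A_i=2\cdot8^{i-1},\qquad\omega_1=\delta'/N,\qquad\omega_{i+1}=\omega_i^3,\qquad\rho_i=4N\omega_i .$$
Here $\delta'=N^{-c_1}$ for a large integer constant $c_1$. Let $G_0=6A_{10}$ and $D=8G_0/\gamma$.

The next device removes small amounts of flow at a high cost.

**Lemma 9 (outlets).** *Suppose a node $X$ emits a mass $m$ during one interval, in which it grows continuously. Suppose that, for some $\sigma\ge3D$, the interval lies in round $\sigma$ or later, and that until it ends $L_X$ stays within $G_0$ of $(\chi-\sigma)_+$ plus a constant.*

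*Then, for any $\nu>0$, this flow can be passed to a step of the collector of $t$ with growth $\alpha=m/\nu$. The cost is at most $3\nu$ further units of flow per unit of growth of $L_t$.*

*Proof.* Take servers $sf$, $vw$ and $gt$ of capacities $2\nu$, $\nu$ and $\nu$. Take links $fv$, $wg$, $ft$, $sg$ and $Xv$, and a link from $w$ to the collector. Let $L_f=\max\{L_t/2,\,L_t-D\}$. Let $\theta_1$ be the time at which $L_t$ is $D$ below its value at the start of the interval.

Until $\theta_1$, put $L_v=L_f$ and $L_w=L_g=L_t$. The path $s,f,v,w,g,t$ carries $\nu$ units per unit of growth of $L_t$. Any further flow that the server $sf$ must carry takes the link $ft$. This occurs only when $L_t\ge2D$, and then $L_t-L_f=D$ is at its maximum.

After $\theta_1$, the nodes $v,w,g$ are constant, and the server $gt$ is fed from $s$. At the start of the interval, raise $v$ by $D/(1+\gamma)+2G_0$. Then $v$ dominates $X$, because $f$ keeps pace with $t$ whenever $\chi\ge\sigma$.

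During the interval $v$ moves with $X$. Its total growth since $\theta_1$ is at most $D/(1+\gamma)+4G_0\le D$. So it overtakes neither $f$ nor $w$. The flow makes $w$ grow by $m/\nu$, and $t$ dominates $w$. $\square$

### 7.2. Lines and families

A *line* is a sequence of stores of equal length $q$ and margin $\rho$, joined end to start by links. Suppose its unloaded stores have label $\lambda$, and the node preceding the first of them has label at least $\lambda+\rho$. To *extend* the line is to load that store and then raise the later ones to $\lambda+q$. The line can then be extended again. Its links never have a positive label difference.

**Definition 10.** A *family* of period $A$ is a set of stores with the same cells and margin, and with length at most $A/2$. They are loaded in intervals $J_0,J_1,\dots$ lying in rounds $\sigma,\sigma+A,\dots$. After subtracting a constant from all its labels, we require:

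- all labels start at $-A$ or above;
- all labels are at most $mA$ before $J_m$, and at most $(m+1)A$ after the last interval $J_m$;
- at the start of $J_m$, every store not yet loaded has label $mA$;
- during $J_m$, only the stores being loaded move.

The *width* of the family is the largest total capacity loaded in one interval.

The construction has $P$ *columns*. Each contains a *main line* of capacity $K/P$, made of one-cell stores of length $1$ and margin $\rho_1$. The line has unused links from $s$ and to $t$. In column $p$ it is extended once per round, starting in round
$$\sigma_p=\lceil3D\rceil+(P-p+1)\Delta,\qquad \Delta=40A_{10}.$$
Its even stores and its odd stores form two families of period $A_1$.

### 7.3. Machines

Each family of period $A=A_i$ is loaded by a *machine* of level $i$, with windows $\omega=\omega_i$. The base $Z$ of the machine is the end of a collector. It has label $0$ before $J_0$ and grows from $mA$ to $(m+1)A$ in $J_m$. By Definition 10, Lemma 6 applies in each $J_m$, with $\beta=L_Z-A-\rho_i$. It remains to remove the flow from the tops.

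Let $i\le9$, and write $\rho'=\rho_{i+1}$. Corresponding machines in the columns that have started run at the same time, as passes in series. This is possible because $\Delta$ is a multiple of every period. The first of these passes is driven by idle steps, and the compressors of column $P$ feed the collector of $t$.

Between $\bar o$ and the gates we place a *lane* of capacity $C\omega/A$. There is one lane for each window and each class of $m$ modulo $4$. Number its uses $\mu=1,2,\dots$, and add a use $0$, without flow, $4A$ rounds before the first. Put $\lambda_\mu=4A\mu$. A lane consists of a switch followed by a conveyor. All its stores have length $4A$ and margin $\rho'$, and all its labels start at $0$.

*The switch.* This is a complete binary tree of height $O(\ln r)$, directed to the root, whose leaves are the uses in order. The node $\bar o$ of use $\mu$ is linked to leaf $\mu$. The edge leaving a tree node $c$ is a line, with a one-cell store for each leaf below the sibling of $c$. Use $\mu$ proceeds in three stages.

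1. Raise to $\lambda_\mu$ all unloaded stores, and all tree nodes with no leaf smaller than $\mu$ below them.
2. For $j=0,1,\dots$ in turn, let $c$ be the sibling of the ancestor of leaf $\mu$ at height $j$, and extend the line leaving $c$. If this is the first extension of that line, first raise $c$ to $\lambda_\mu+\rho'$. To do so, raise its whole subtree if $c$ lies to the right, and the path from leaf $\mu-1$ to $c$ if it lies to the left.
3. When the window starts, raise the path from leaf $\mu$ to the root to $\lambda_{\mu+1}-A$. In the window this path carries the flow and grows to $\lambda_{\mu+1}$.

Stages 1 and 2 take place in the round of the use, before the machine runs.

No link of the switch ever has a positive label difference, and the links of the path have difference $0$ in the window. We check this stage by stage.

- In stage 1, the first unloaded store of a line follows one of three things: a store ending at $\lambda_\mu+\rho'$, a tree node that is raised too, or a node on the path of use $\mu-1$, which is at $\lambda_\mu$. The lines entering a raised tree node are unloaded.
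- In stage 2, a subtree to the right contains only unloaded stores. Every other line entering the path from leaf $\mu-1$ to $c$ received its last store in use $\mu-1$, so it ends at $\lambda_\mu+\rho'$.
- In stage 3, every other line entering the path has just been extended, so it ends at $\lambda_{\mu+1}$ or above. The loaded stores on the path end at or below $\lambda_\mu+\rho'$, so the jump empties them.

Next consider the link from $\bar o$ to leaf $\mu$. Take any time before the window, and let $\mu'$ be the last use begun by then, or $0$ if there is none. From that time to the start of the window, the leaf grows by at least
$$4A(\mu-\mu')+3A-\rho'.$$
Since $L_{\bar o}\ge L_Z-A-\rho_i$, the node $\bar o$ grows by at most $4A(\mu-\mu')+2A+\rho_i$. So the leaf dominates $\bar o$.

After its use, the leaf may be raised once more, by $\rho'$. To allow this, just after the machine has run we send flow from $s$ by a link into the top $o$, which is now constant. This flow passes the server $o\bar o$ until $\bar o$ has grown by $\rho'$, and it leaves through an outlet. The hypothesis of Lemma 9 holds, with $\sigma$ the first round of the machine. So the link to the leaf satisfies (L).

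*The conveyor.* This is a line leaving the root, with cells of length $\delta'$. Its store $\mu$, for $\mu=0,1,\dots$, is loaded $16A$ rounds before use $\mu$, and it covers the labels from $\lambda_\mu+\rho'$ to $\lambda_{\mu+1}+\rho'$.

A loaded node has as label the larger of its loaded position and $L_{\rm root}+\rho'$. So the link from the root has difference at most $\rho'$, with equality when it is used. In use $\mu$ the root pushes the nodes in the last quarter of store $\mu$ one after another, and these are the gates.

*The compressors.* Suppose the machine runs in round $\chi_0$, and let $\sigma_c$ be the round in which the conveyors of this class are first extended. We load the layers for this run in round $\chi_0-10A$, as loose stores supplied by Proposition 8. They are loaded under $t$, along a function that until then equals
$$c=\min\{(\chi-\sigma_c)_+,\ \chi_0-10A-\sigma_c\}.$$
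We shall see in §7.5 that $c$ grows by at most $1$ while the list is loaded.

Until it is loaded, a gate has label at least $(\chi-\sigma_c)_+-1$. From then until its sub-window it is constant, at a value no larger than $\chi_0-12A-\sigma_c+\rho'$. Hence the first layer dominates the gates.

By Lemma 7, each later layer dominates the one before it, and $c$ dominates the last. The base in the next column starts in a round $\sigma'\le\sigma_c$. From any earlier time until round $\chi_0$, it grows by at least $\chi_0-\max\{\chi,\sigma'\}-A$. Since $c$ stops moving in round $\chi_0-10A$, that base dominates $c$. So does $t$.

*The new families.* Fix a machine, a class of lanes and a parity of $\mu$. The stores on the tree edges of one height form a family of period $8A=A_{i+1}$, and so do the conveyor stores.

For the switch, stage 2 at height $j$ raises only stores of smaller height. So when their turn comes in use $\mu$, the unloaded stores of height $j$ are at $\lambda_\mu$, and those loaded in use $\mu-2$ or earlier are at most at $\lambda_\mu$. For the conveyor the same bounds hold when store $\mu$ is loaded, because the root lags behind.

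Each new family has width at most the rate of the machine, and it starts at most $20A$ rounds earlier than the machine. Thus every machine starts after round $3D$. Each machine creates $O(\ln r)$ families, and these are loaded by machines of the next level.

### 7.4. The last level

A machine of level $10$ uses a ladder with $h=1$, and its base is driven by idle steps. Its columns run one after another.

In each period its tops feed a new collector, whose capacity is the rate of the machine. This collector has label $\beta$ beforehand. It begins with an idle step of length $A+\rho_{10}$, so it dominates the tops. Its end grows by at most $5A$ and feeds an outlet. No further stores are needed.

### 7.5. Proof of the lower bound in Theorem 1

*Rates.* In the first column, give the machines of level $i$ the rate $C_i$, where $C_1=K/(P\eta)$ and $C_{i+1}=3C_i/\eta$. At level $10$ we use $\eta=1/2$. Since the rates in the other columns lie between $C_i$ and $3C_i$, these rates cover the widths of all families. Thus
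$$C_i=O\big(K/(Pr^i)\big)\quad(i\le9),\qquad C_{10}=O(r^{-9}).$$
A column has $O(\ln r)^{i-1}$ machines of level $i$.

*One round.* We check that the steps of the collector of $t$ fit in a round.

- By (4), the layers loaded in a round have total volume $\sum_{i\le9}O(\ln r)^{i-1}PC_i\,O(r)=O(K)$. By Proposition 8 their supplies have mass $O(1)$.
- There are $r^{O(1)}$ such batches, of length at most $\delta'$. If $c_1$ is large, their steps, including the idle ones, have $\sum\alpha\le1/4$.
- The compressors of column $P$ deliver a mass $O(1)$, with $\sum\alpha=O(\ln r)^8/P$.
- Let $\Xi_i$ bound the number of outlets of level $i$ used in a round. Give such an outlet, of mass $m$, the capacity $\nu=40\,\Xi_im$. Then the outlets have $\sum\alpha\le1/4$ per round.

The outlets of level $i$ have total capacity at most $40r^4\Xi_i^2\max m$. For $i\le9$ we have $\Xi_i\le r^{O(1)}/\omega_i$ and $m\le\rho_{i+1}=4N\omega_i^3$. For $i=10$ we have $\Xi_i\le r^2O(\ln r)^9$ and $m=O(r^{-9})$. In both cases the total capacity tends to $0$ as $r\to\infty$.

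So for a large constant $C_0$, these steps make $L_t$ grow by at most $1$ per round, as required. The plan ends with $T=(1+\gamma)r^4$. It carries between $C_0$ and $2C_0$ units of flow per unit of growth of $L_t$, so $M\le2C_0T$.

*The graph.* Order the nodes by columns. Within a column, take first the collectors of the bases, then the main line, then the tops and lanes level by level, and then the compressors layer by layer with their supplies. Each ladder is placed inside the store it replaces. The outlets and the collector of $t$ come last. All edges point forward, so the graph is acyclic. It has $2^{O(r)}$ nodes and edges.

*The optimum.* Apply Proposition 4 with $u$ large. The equilibrium has makespan $T-o(1)$, and a constant fraction of the mass arrives after time $T/3$.

The links inside a main line, including those of its strands, get travel time $0$, because their label differences start at their maxima. The link from $s$ gets travel time $\rho_1$. The last node of the line has label at least $(\chi-\sigma_p)_+-1$, so its link to $t$ gets travel time at most $\gamma r^4+\sigma_p+1=O(T/K)$.

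The main lines therefore carry a static flow of value $K$ on paths of length $O(T/K)$. By §2.2,
$$T^*\le M/K+O(T/K)=O(T/K).$$
Hence the makespan and the average arrival time both exceed their optima by a factor $\Omega(K)=\Omega(r^2/\ln r)$. Given $n$, take $r$ to be a small constant times $\ln n$. $\square$

## 8. Concluding remarks

Koch and Skutella [8] began the study of efficiency in this model. They showed that the amount of flow delivered by a deadline can be smaller than optimal by an unbounded factor. That does not bound the makespan from below, since the optimum may deliver its extra flow just before the deadline. Unbounded makespan ratios are also known when particles minimize costs subject to a deadline [10], which is a different game.

The proof of Proposition 2 starts from an idea of [1, 5]: bound the growth of the queues by summing $1-\lambda_v/\lambda_w\le\ln(\lambda_w/\lambda_v)$ along the flow. That sum depends on the inflow rate, which is why those papers must restrict the instance. Our addition is to weight it by the future growth of the labels, which removes this dependence.

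The compressors exploit a phenomenon pointed out in [3] and exhibited in [4]: flow that enters at different times can later be superposed. The potential in §9 is modelled on those of Cominetti, Correa and Olver [4] and of Olver, Sering and Vargas Koch [9]. The continuity theorem of [9] does not cover our limit, in which the inflow rate tends to infinity.

Theorem 1 also measures how badly monotonicity fails. By [5], lowering the inflow rate to that of an optimal flow brings the equilibrium within a factor $e/(e-1)$ of $T^*$. On our networks, this shortens the makespan by a factor $\Omega(\log^2n/\log\log n)$. Conversely, lowering the inflow rate, reducing capacities or deleting edges cannot reduce $T^*$. So none of these measures can gain more than a factor $O(\log^2n)$.

Several questions remain. We do not know whether the factor $\log\log n$ is necessary. It enters §6 twice, through the loss in each transfer and through the branching of the recursion. Our constants are very large and the construction is far from series-parallel, so a constant bound may still hold for series-parallel or planar networks. Finally, the upper bound uses the constant inflow rate to ensure $H_s\ge0$. For the general inflows of [3], the order of the price of anarchy is open.

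## 9. Appendix: Realizing a plan

*Proof of Proposition 4.* Subtract from each label its initial value. Use the mass $\varphi\in[0,M]$ sent so far as the parameter, taking right limits. After the subdivision, every node other than $s$ either is the head of a single server or is entered by links only.

Call a Lipschitz pair $(L,x)$ a *solution* if:

- $L_s=0$, $x(0)=0$, and $x'$ is a unit $s$-$t$ flow;
- (S) holds;
- $L_w=\min_{vw}(L_v+\tau_{vw})$ at the nodes entered by links, and only links attaining the minimum carry flow.

*Step 1: the plan gives a piecewise linear solution.* Keep the flows, and define labels $L^*$ in topological order by (S) and the minimum rule. They are continuous and piecewise linear, and $L^*\ge L$.

By induction, $L^*=L$ at every node that carries flow just after $\varphi$. For a link with flow,
$$L_w^*\le L_v^*+\tau=L_v+\tau=L_w.$$
For a server with flow, the maximum in (S) is attained at some $\psi$ just after which the server carries flow, and there $L_v^*=L_v$. So links with flow attain the minimum, and $L_t^*=L_t$. From now on write $L$ for $L^*$.

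*Step 2: limits of equilibria are solutions.* As the graph is acyclic, the link capacities can be chosen in topological order so that links never have queues. On a server, (E3) and $\ell_w\ge\ell_v$ are the differential form of (S). So an equilibrium satisfies all the conditions above, except that $\ell_s=\varphi/u$.

For $u\ge1$ the equilibria are uniformly Lipschitz, and the conditions are preserved under uniform limits. It therefore suffices to show that every solution $(\tilde L,\tilde x)$ has $\tilde L=L$.

*Step 3: uniqueness.* The labels agree at $0$. Suppose they agree up to $\varphi_0<M$. By continuity, it is enough to show that they agree a little longer.

Choose an interval starting at $\varphi_0$ on which $L$ and $x$ are linear, with slopes $\lambda_v$ and $y_e$. Choose it so short that the queues that are positive at $\varphi_0$, and the links that are slack at $\varphi_0$, remain so in $\tilde L$. Let $S=\{v:\lambda_v=0\}$. Then $s\in S$ and $t\notin S$.

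In any solution, almost everywhere, a link with flow has the same speed at both ends, and a server with flow has a head of positive speed. A link with $\lambda_w>\lambda_v$ is slack at $\varphi_0$, so it carries no flow in either solution.

Call a server $e=vw$ with $v\in S$ and $w\notin S$ an *entry*. Its queue grows in $L$, so $y_e=\nu_e\lambda_w>0$. Following this flow backwards from $v$, we meet only links. So $L_v$ is the length of a path of links from $s$. That length bounds $\tilde L_v$, which is therefore constant. It follows that $\tilde x_e'=\nu_e\tilde L_w'$, and that the flow $\tilde x'$ also reaches $v$ by links only.

Hence, in both solutions, every flow path leaves $S$ through its first server, which is an entry, and never returns. Call an edge *inner* if both its ends lie outside $S$.

For $v\notin S$ put $\psi_v=(\tilde L_v-L_v(\varphi_0))/\lambda_v$, and define
$$\Phi=\psi_t-(\varphi-\varphi_0)-\sum_{\text{inner servers}}\nu_e\lambda_w(\psi_w-\psi_v).$$
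On entries $\tilde x_e'=y_e\psi_w'$, so $\sum_{\rm entries}y_e\psi_w=\varphi-\varphi_0$. Flow conservation then gives
$$\psi_t-(\varphi-\varphi_0)=\sum_{\rm inner}y_e(\psi_w-\psi_v).$$
A link with $y_e>0$ has $\psi_w\le\psi_v$. A server with $y_e<\nu_e\lambda_w$ is empty in $L$, so it has $\psi_w\ge\psi_v$. Hence $\Phi\le0$.

Next, almost everywhere, each inner server satisfies
$$\nu_e\lambda_w(\psi_w'-\psi_v')\le\tilde x_e'\ln(\psi_w'/\psi_v'),$$
with equality only if $\psi_w'=\psi_v'$. The right side is read as $0$ if $\tilde x_e'=0$. There are two cases.

- If the queue is positive in $\tilde L$, then $\tilde x_e'=\nu_e\lambda_w\psi_w'$, and the inequality follows from $1-z\le-\ln z$.
- Otherwise the server was empty at $\varphi_0$, so $z=\lambda_w/\lambda_v\ge1$. Both ends have the same speed $\xi$, and $\tilde x_e'\le\nu_e\xi$. The inequality then reads $\nu_e\xi(1-z)\le-\tilde x_e'\ln z$, which holds.

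Inner links with flow have $\psi_w'\ge\psi_v'$. Summing over the inner edges gives
$$\Phi'\ \ge\ \psi_t'-1-\ln\psi_t'+\sum_{\rm entries}y_e\psi_w'\ln\psi_w'\ \ge\ 0 .$$
The last sum is nonnegative by Jensen's inequality, since $\sum y_e=\sum y_e\psi_w'=1$ over the entries.

As $\Phi(\varphi_0)=0$ and $\Phi\le0$, all these inequalities are equalities. So $\psi_w=\varphi-\varphi_0$ on entries, and $\psi_w=\psi_v$ on inner servers. Servers with head in $S$ carry no flow in either solution, so (S) determines their heads from their tails. Induction in topological order now gives $\tilde L=L$ on the interval. $\square$
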